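# An Efficient Approximation Scheme for Exact Bisection in Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimum bisection of a graph is a cheapest cut whose two sides have the same size. We give an *efficient* polynomial-time approximation scheme for this problem in planar graphs, and more generally in graphs that exclude a fixed minor. The balance is not relaxed.

In detail, let $G$ be an $n$-vertex $K_h$-minor-free graph with edge costs and with integer vertex weights summing to $W$. For any attainable target $t$, our randomized algorithm finds a vertex set of weight exactly $t$ whose cut is within a factor $1+\varepsilon$ of the cheapest such cut. It takes time $2^{(h/\varepsilon)^{O(1)}}(n+W)^{O(1)}$, where both hidden constants are absolute. This answers simultaneously two questions of Fox, Klein, and Mozes, whose planar scheme relaxes the balance and has $\varepsilon$ in the exponent of $n$. As a by-product we obtain a quasi-polynomial-time approximation scheme for minimum linear arrangement in the same graphs.

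## 1 Introduction

Cutting a graph roughly in half is one thing, and cutting it exactly in half is another. A *bisection* of an $n$-vertex graph divides the vertices into parts of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Finding one that cuts the fewest edges is NP-hard [GJS76].

**Background.** For general graphs, Räcke [Räc08] gave an $O(\log n)$-approximation. Feige and Krauthgamer [FK02] had earlier reached that ratio for planar and minor-free graphs. Better ratios are available when the balance is relaxed: $O(\sqrt{\log n})$ in general graphs [ARV09], and $2$ for $\frac13$-balanced cuts in planar graphs [GSV99].

Fox, Klein, and Mozes [FKM15] gave a bicriteria scheme for planar graphs. It returns a cut of cost at most $1+\varepsilon$ times that of a minimum bisection, with at least a $\frac12-\varepsilon$ fraction of the vertices on each side. Its dynamic program has width $\mathrm{poly}(1/\varepsilon)\log n$, so it takes time $n^{\mathrm{poly}(1/\varepsilon)}$. They asked whether the degree of the polynomial can be made independent of $\varepsilon$, and whether the error in the balance can be removed.

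**Our results.** One algorithm does both.

**Theorem 1.1.** *There is a randomized algorithm that, given $0<\varepsilon<1$ and an $n$-vertex planar graph, runs in time $2^{(1/\varepsilon)^{O(1)}}n^{O(1)}$ and returns a bisection. With probability at least $1/2$, the bisection cuts at most $1+\varepsilon$ times the minimum number of edges.*

In particular, polynomial time suffices for a ratio of $1+(\log n)^{-\Omega(1)}$. Repetition reduces the failure probability.

The algorithm uses no planar duality. It handles any excluded minor, edge costs, vertex weights, and any target. Write $\mathrm{cut}(X)$ for the total cost of the edges leaving $X$.

**Theorem 1.2.** *Let $G$ be a $K_h$-minor-free graph with nonnegative edge costs and with nonnegative integer vertex weights $w$ summing to $W$. Let $t$ be the weight of some vertex set, and let $0<\varepsilon<1$. A randomized algorithm returns a set $X$ with $w(X)=t$ such that, with probability at least $1/2$,*
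$$\mathrm{cut}(X)\le(1+\varepsilon)\min\{\mathrm{cut}(S):w(S)=t\}.$$
*Its running time is $2^{(h/\varepsilon)^{O(1)}}$ times a polynomial in $W$ and the input length. The degree of this polynomial is an absolute constant.*

Trying every $t$ gives efficient schemes for minimum $b$-balanced cut, uniform sparsest cut, and small-set expansion in minor-free graphs.

For weights written in binary, even deciding whether $t$ is attainable is NP-hard. In that setting the error in the balance can be made inverse polynomial.

**Corollary 1.3.** *Let the vertex weights be arbitrary nonnegative rationals, suppose some set has weight $bW$, and let $0<\xi<1$. One can find a set of weight in $[(b-\xi)W,(b+\xi)W]$ whose cut, with probability at least $1/2$, costs at most $1+\varepsilon$ times that of the best set of weight $bW$. The time is $2^{(h/\varepsilon)^{O(1)}}$ times a fixed polynomial in $1/\xi$ and the input length.*

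One of our lemmas also applies to *minimum linear arrangement*. This problem asks for a numbering of the vertices by $1,\dots,n$ that minimizes the sum, over the edges, of the cost times the difference between the endpoints' numbers. Rao and Richa [RR04] gave an $O(\log\log n)$-approximation for planar and minor-free graphs.

**Theorem 1.4.** *Minimum linear arrangement in $K_h$-minor-free graphs can be approximated deterministically within $1+\varepsilon$ in time $2^{(h\varepsilon^{-1}\log n)^{O(1)}}$ times a polynomial in the input length.*

### 1.1 Related work

Besides [FKM15], the closest work concerns metric embeddings. Cohen-Addad, Le, Pilipczuk, and Pilipczuk [CLPP23] embedded minor-free metrics of polynomial aspect ratio into graphs of polylogarithmic treewidth, with expected distortion $1+\varepsilon$. For planar graphs, Chang et al. [CCC+25] reduced the treewidth, and Le [Le26] recently reached $O(\varepsilon^{-1}\log n)$.

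Statements about distances can be converted into statements about cuts [Räc08, AF09]. However, dynamic programming at treewidth $O(\varepsilon^{-1}\log n)$ takes time $n^{O(1/\varepsilon)}$, and logarithmic treewidth is necessary for such embeddings [CG04]. Our main contribution, in Sections 5–8, is to remove $\varepsilon$ and $h$ from the exponent of $n$.

The separators of Section 4 are a form of the *stochastic balanced cuts* of [CLPP23, CCC+25, Le26]. Le's constructions also use small sets that hit balls. We include a proof because we need a size bound that is independent of $n$ and polynomial in $h$.

For dense graphs, an approximation scheme for bisection was given in [AKK99]. Bisection is fixed-parameter tractable in the cut size [CLPPS19], now in single-exponential time [Kum26, AKW26]. In general graphs it has no approximation scheme unless NP has randomized subexponential algorithms [Kho06].

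We borrow several classical devices:

- portals [AGKKW98];
- greedy selection of disjoint balls [MP03];
- a quadratic potential for averaging [Bla56];
- reweighting by doubling [Cla95];
- maximal dissociated sets [TV06];
- iterated basic solutions [BF81];
- exchanges based on equal subset sums [ES06];
- merging chains by slope [Sid75].

## 2 Overview

We outline the algorithm for Theorem 1.2. Let $S$ be an optimal set, and let $\mathrm{OPT}=\mathrm{cut}(S)$. In this section $h$ and $\varepsilon$ are fixed and $W$ is polynomial in $n$.

### 2.1 Framework

A *piece* is an induced subgraph of $G$ together with edges to two terminals. The terminals stand for vertices whose sides have already been decided. The algorithm has three steps.

1. *Search step.* Build a random tree of polynomially many pieces. Some of these pieces divide the instance so that $S$ costs little more than $\mathrm{OPT}$ in total. Apart from negligible exceptions, each of them contains only a $1/\mathrm{polylog}(n)$ fraction of the optimal cut.

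2. *Candidate step.* For each piece, compute a list of vertex sets. For every set $X$ in the piece, the list contains:
   - a *crude substitute*, which has the same weight as $X$ and at most $O(\log n)$ times its cost;
   - $q=\mathrm{polylog}(n)$ sets whose average weight is exactly $w(X)$ and whose average cost barely exceeds that of $X$.

3. *Dynamic-programming step.* Combine the candidates along the tree, and return the cheapest combination of weight $t$.

The algorithm never solves a piece accurately at a prescribed weight. Instead, the errors in weight cancel across pieces. By the sunflower lemma, all but polylogarithmically many pieces can each use one of their $q$ sets so that the errors sum to exactly zero and the total cost is at most the average. The remaining pieces hold so little of the optimal cut that crude substitutes suffice for them.

The search step is efficient because it only has to divide the optimal *cut* by a polylogarithmic factor. This needs far fewer levels of separators than dividing the *graph* down to single vertices. The location of the cut is unknown, but $O(\log n)$ guesses of constantly many bits each are enough to find it.

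### 2.2 Candidate construction overview

For the candidate step, we minimize a convex extension of the cut function over the convex hull of the crude solutions of weight $t$. The level sets of the minimizer have the right average weight and cost. However, their coefficients are arbitrary rationals, whereas the sunflower argument needs multiples of $1/q$.

Rounding the coefficients changes the weight. We repair the error with moves that exchange vertices between two crude solutions, since such moves can be made in either direction. Their weights are generated by only $O(\log n)$ integers, so we record weights as vectors of that dimension. A recursive separator decomposition lets us round while keeping this vector small, and then a few moves cancel the error exactly.

## 3 Preliminaries

**Parameters.** Let $C$ be a sufficiently large absolute integer. Let $s$ be the least integer such that $s\ge\max\{h,C^2/\varepsilon\}$ and $s^C\ge\log_2(n+W)$. Put
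$$\sigma=1/s,\qquad L=s^C.$$
Call an algorithm *fast* if its running time is $2^{O(L)}$ times a polynomial in its input length. Since $2^{O(L)}=2^{(h/\varepsilon)^{O(1)}}(n+W)^{O(1)}$, it suffices to give a fast algorithm with ratio $1+O(\sigma)$.

The constants in running times and in the size of the search tree may depend on $C$. All other hidden constants, including those in $L^{O(1)}$, are independent of $C$.

**Bounding the costs.** Merge parallel edges, and delete loops and edges of cost zero. The case $\mathrm{OPT}=0$ is a subset-sum problem on the components, so assume $\mathrm{OPT}>0$.

Guess the largest edge cost $c^*$ in an optimal cut. Cap all costs at $4n^2c^*$, and round them up to multiples of $\sigma c^*/n^2$. The optimum grows by a factor of at most $1+\sigma$, and no 2-approximate solution cuts a capped edge. After scaling, the costs $c(e)$ are positive integers whose sum is $2^{O(L)}$.

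**Networks and pieces.** A *network* is a graph with edge costs on a vertex set $U\cup\{\bot,\top\}$, where $U\subseteq V(G)$. The vertices $\bot$ and $\top$ are its *terminals*. Edges with both ends in $U$ are *inner*. For $X\subseteq U$, let $g(X)$ be the cost of the edges leaving $X\cup\{\top\}$, and let $\mathrm{in}(X)$ be the cost of the inner edges among them. We add a subscript when the network needs to be named.

A *piece* is a network whose inner graph is $G[U]$. The input graph is a piece with isolated terminals.

**Detours.** To *detour* an inner edge $e=uv$ through a *portal* $z\in U$, choose a path of inner edges from $u$ to $z$. Then replace $e$ by edges $uz$ and $zv$, each of cost $c(e)$.

A *detouring* does this simultaneously for a set of edges. The *load* of an original edge is twice the total cost of the detoured edges whose paths contain it.

If $g'$ is the cost function after a detouring, then for every $X$,
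$$g(X)\le g'(X)\le g(X)+\sum_{e\text{ inner, cut by }X}\mathrm{load}(e).\tag{1}$$
Indeed, detouring $uv$ never makes a cut cheaper. It adds at most $2c(uv)$, and it adds something only if $X$ separates $u$ from $z$. In that case $X$ cuts the chosen path.

In each network we construct, every edge of $G$ has been detoured at most once. Total costs therefore remain $2^{O(L)}$.

## 4 Portal separators

Let $\pi$ be a nonnegative measure on $U\subseteq V(G)$. A *portal separator* for $\pi$ consists of a partition $(U',Z,U'')$ of $U$ with $\pi(U'),\pi(U'')\le\frac23\pi(U)$, together with a detouring of the edges between $U'$ and $U''$ through portals in $Z$. After the detouring, no edge joins $U'$ to $U''$.

We use two known results.

**Lemma 4.1 (Klein, Plotkin, and Rao [KPR93]; see also [FT03]).** *Let a $K_h$-minor-free graph have edge costs $c$ and lengths $\ell$, and let $\Delta>0$. In polynomial time one can delete edges of total cost $O(h^3)\sum_e c(e)\ell(e)/\Delta$ so that any two vertices in the same remaining component are at distance at most $\Delta$ in the original graph.*

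**Lemma 4.2 ([Tho84, AST90]).** *A simple $K_h$-minor-free graph on $N$ vertices has $O(h^2N)$ edges. A tree decomposition of it of width $O(h^{3/2}\sqrt N)$ can be found in polynomial time.*

The treewidth bound extends to graphs with a small vertex cover.

**Lemma 4.3.** *Given a $K_h$-minor-free graph and a vertex cover of size at most $N$, where $N\ge1$, one can find a tree decomposition of width $O(h^{5/2}\sqrt N)$ in polynomial time.*

*Proof.* Scan the vertices outside the cover. If the current vertex has two neighbors that are not yet *linked*, keep it and link one such pair through it. Otherwise discard it. The links form a simple minor on the cover, so $O(h^2N)$ vertices are kept.

Apply Lemma 4.2 to the subgraph induced by the cover and the kept vertices. Whenever a bag contains a kept vertex, add the pair linked through it. The result is still a tree decomposition, its bags are at most three times as large, and every linked pair shares a bag.

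The neighbors of a discarded vertex are pairwise linked. By the Helly property of subtrees, they lie in a common bag. Attach a copy of that bag with the discarded vertex added. ∎

**Lemma 4.4.** *Given $\pi$, positive lengths $\ell$ on the edges of $G[U]$, and $0<\delta<1$, one can find in polynomial time a portal separator with $|Z|=O(h^8/\delta^2)$ and*
$$\sum_e\mathrm{load}(e)\ell(e)\le\delta\sum_e c(e)\ell(e).\tag{2}$$

*Proof.* If $\pi$ vanishes, take $U'=U$. Otherwise scale so that $\pi(U)=1$ and, if there are any edges, $\sum_e c(e)\ell(e)=1$.

We will find $Z$ and a set $E'$ of edges of $G[U]-Z$ such that every component of $G[U]-Z-E'$ has measure at most $1/2$, and
$$\sum_{e\in E'}c(e)\rho(e)\le\delta/2.\tag{3}$$
Here $\rho(v)$ is the $\ell$-distance from $v$ to $Z$, and $\rho(uv)=\min\{\rho(u),\rho(v)\}$.

This suffices. The components can be grouped into two sides of measure at most $2/3$ each. Every edge between the sides lies in $E'$, and we detour it along a shortest path from its nearer end to $Z$.

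If no component of $G[U]$ has measure above $1/2$, take $Z$ and $E'$ empty. Otherwise work in the unique such component $J$. Let $\gamma<1/2$ be a parameter, fixed at the end.

*Choosing the portals.* Give each vertex $v$ the *mass* $\pi(v)+\sum_{e\ni v}c(e)\ell(e)$. The total mass of $J$ is between $1/2$ and $3$. Let $r(v)$ be the least radius at which the closed ball around $v$ has mass at least $\gamma$.

Scan these balls by increasing radius, selecting each one that is disjoint from those already selected. Let $Z$ be the set of selected centers. Then $|Z|\le3/\gamma$, and $\rho(v)\le2r(v)$ for every $v$.

*Rescaling.* On $J-Z$ define new costs $\hat c(e)=c(e)\rho(e)$ and new lengths $\hat\ell(e)=\ell(e)/\rho(e)$. Thus $\hat c\hat\ell=c\ell$.

Consider a path from $v$ in $J-Z$ that has $\hat\ell$-length at most $1/4$ and $\ell$-length $\lambda$. Each of its edges has $\rho(e)\le\rho(v)+\lambda$. Hence $\lambda\le(\rho(v)+\lambda)/4$, which gives $\lambda\le\rho(v)/3<r(v)$. Consequently every $\hat\ell$-ball of radius $1/4$ has mass less than $\gamma$.

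*Clustering.* Apply Lemma 4.1 to $J-Z$ with $\hat c$, $\hat\ell$, and $\Delta=1/8$. Call the resulting components *clusters*. Each has measure less than $\gamma$. The *price* of a cluster is the $\hat c$-cost of the edges leaving it. The prices sum to $O(h^3)$.

Every cluster also lies in a set of measure less than $\gamma$ whose boundary in $J-Z$ has $\hat c$-cost at most $8\gamma$. To find this set, take an $\hat\ell$-ball around a vertex of the cluster, with radius uniform in $[1/8,1/4]$. An edge is cut with probability at most $8\hat\ell(e)$, and only if it touches the ball of radius $1/4$. The expected cost is therefore at most $8\gamma$, and we choose the best radius.

Begin with each cluster as its own *group*. The price of a group is the sum of the prices of its clusters. While two adjacent groups both have price below $\gamma$, merge them. At the end, a group of several clusters has price below $2\gamma$.

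Contracting the groups gives a minor of $G$. In it, the $O(h^3/\gamma)$ groups of price at least $\gamma$ form a vertex cover. By Lemma 4.3, it has a tree decomposition of width $O(h^4/\sqrt\gamma)$. Choose a bag whose removal leaves components of measure at most $1/2$.

*Cutting.* For each group in that bag, add edges to $E'$ as follows.

- If the group is a single cluster, add the boundary of the ball found above.
- Otherwise, add all edges leaving any of its clusters.

A component of $J-Z-E'$ that meets a group in the bag has measure less than $\gamma$. Every other component has measure at most $1/2$.

Each group in the bag contributes at most $8\gamma$ to $\hat c(E')$, so $\hat c(E')=O(h^4\sqrt\gamma)$. A suitable $\gamma=\Theta(\delta^2/h^8)$ gives (3). ∎

The next lemma passes from lengths to cuts, in the manner of [Räc08, AF09].

**Lemma 4.5.** *Suppose that, for any positive lengths, a procedure returns a detouring of $G[U]$ satisfying (2). Then polynomially many calls produce a list of its outputs in which every edge $e$ has average load at most $4\delta c(e)$.*

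*Proof.* Assume there are $m\ge1$ edges. Maintain a vector $y$ indexed by the edges, initially zero, and let $y^+$ be its positive part. In each round put
$$p_e=\frac{y_e^+}{\|y^+\|_1}+\frac1m,$$
omitting the first term if $y^+=0$. Call the procedure with $\ell(e)=p_e/c(e)$. Let $a_e=\mathrm{load}(e)/c(e)$, and add $a-2\delta\mathbf 1$ to $y$.

By (2), $\sum_e p_ea_e\le2\delta$. Hence $a_e\le2\delta m$ and $\langle y^+,a-2\delta\mathbf 1\rangle\le0$. So $\|y^+\|_2^2$ grows by at most $4\delta^2m^3$ per round. After $m^3$ rounds, every $y_e$ is at most $2\delta m^3$. The average of $a_e$ is then at most $4\delta$. ∎

A *decomposition* of a network is a rooted binary tree with a set $V_\nu\subseteq U$ at each node $\nu$, subject to these conditions:

- The root has $V_\nu=U$, and each leaf has $V_\nu=\emptyset$.
- If $\nu$ has children $\nu'$ and $\nu''$, then $V_\nu$ is partitioned into $V_{\nu'}$, $Z_\nu$, and $V_{\nu''}$, and no edge joins $V_{\nu'}$ to $V_{\nu''}$.

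The *boundary* $B_\nu$ is the union of the sets $Z$ at the proper ancestors of $\nu$. Every edge leaving $V_\nu$ ends in $B_\nu$ or at a terminal. Siblings have the same boundary.

**Lemma 4.6.** *There is a positive integer $k=L^{O(1)}$ and a fast algorithm that, given a piece $P$, returns a list of networks on the same vertices, called hosts. Each host $H$ comes with a decomposition of depth at most $3L$ whose boundaries have size at most $k$. For every $X$, each host satisfies $g_H(X)\ge g_P(X)$, and the average of $g_H(X)$ over the list is at most $(1+\sigma)g_P(X)$.*

*Proof.* Fix lengths. Apply Lemma 4.4 recursively to the graphs $G[V_\nu]$, with the uniform measure and $\delta=\sigma/(12L)$. The depth is at most $3L$, so the boundaries have size $L^{O(1)}$.

An edge created at $\nu$ has one end in $Z_\nu$ and the other in $V_\nu$. It therefore joins no pair of siblings.

The graphs at any one depth are disjoint, so the combined detouring satisfies (2) with $\sigma/4$ in place of $\delta$. Now apply Lemma 4.5 and (1). ∎

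## 5 The search tree

Each node of the search tree holds a piece and a positive *score* for each of its inner edges. The scores represent a guess about where the optimal cut lies. The root holds $G$ and has depth $0$. Every node of depth less than $60CL$ is expanded by Algorithm 1, using independent randomness.

> **Algorithm 1.** Expand a node whose piece is $P$, with nonterminal vertices $U$.
>
> 1. If the depth is a multiple of $20L$, reset all scores to $1$.
> 2. Let $\pi(v)$ be half the total score of the inner edges at $v$. Using Lemmas 4.4 and 4.5, draw a portal separator $(U',Z,U'')$ for $\pi$ such that $\mathbb E[\mathrm{load}(e)]\le\sigma^4c(e)$ for every inner edge $e$.
> 3. *Pass.* Create a child with the same piece and scores.
> 4. *Focus.* For each side $U'$ and $U''$, create a child with the same piece, doubling the scores of the edges that have both ends in that side.
> 5. *Split.* If fewer than $s^2$ splits lie above this node, do the following for every $Z_1\subseteq Z$. Apply the detouring. Merge $Z_1$ into $\top$ and $Z\setminus Z_1$ into $\bot$. Create a pair of children holding the resulting pieces $P'$ on $U'$ and $P''$ on $U''$, with inherited scores. Edges between the terminals go to $P'$.

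Suppose $X\cap Z=Z_1$ at a split. Then
$$g_{P'}(X\cap U')+g_{P''}(X\cap U'')=g'(X),\tag{4}$$
where $g'$ is the cost function of $P$ after the detouring.

**Lemma 5.1.** *The search tree has $2^{O(L)}$ nodes.*

*Proof.* Each separator has $|Z|=O(h^8\sigma^{-8})=O(s^{16})$. A path from the root is specified by one of five choices at each depth, together with at most $s^2$ sets $Z_1$. The number of nodes is therefore at most $5^{60CL+1}\,2^{O(s^{18})}=2^{O(L)}$. ∎

For the analysis, fix an optimal set $S$ and a number $\eta\ge e^{-s}$. We define a *guided subtree*, starting at the root. At a node, let $F$ be the set of inner edges cut by $S$, and let $D=c(F)$. Follow the first rule that applies.

1. If $D\le\eta\,\mathrm{OPT}$, stop. The node is *small*.
2. If the depth is $60CL$, stop. The node is *unfinished*.
3. If the total load on $F$ exceeds $\sigma^3D$, pass.
4. If the edges of $F$ inside one side cost more than $(1-\sigma)D$, focus on that side.
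5. Split with $Z_1=S\cap Z$, and continue at both children.

After a split, each child has at most a $1-\sigma$ fraction of its parent's value of $D$. Since $(1-\sigma)^{s^2}\le e^{-s}\le\eta$, a guided node with $s^2$ splits above it is small. The split required by the last rule is therefore always available.

Let $P_1,P_2,\dots$ be the pieces at which the guided subtree stops. Their nonterminal vertex sets $U_i$ are disjoint. Write $S_i=S\cap U_i$ and $g_i=g_{P_i}$.

**Lemma 5.2.** $\sum_i g_i(S_i)\le(1+\sigma)\mathrm{OPT}$.

*Proof.* By (1) and (4), a guided split adds at most $\sigma^3D$ to the cost of $S$. The guided nodes at which a given edge is inner form a path, and this path contains at most $s^2$ splits. The total increase is at most $\sigma^3s^2\,\mathrm{OPT}$. ∎

**Lemma 5.3.** *With probability at least $1/2$, the values $D$ at the unfinished nodes sum to at most $2\,\mathrm{OPT}/L^2$.*

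*Proof.* Divide the depths into $3C$ *phases* of $20L$ steps each. Let $D_j$ be the sum of $D$ over the guided nodes at depth $20Lj$. Thus $D_0=\mathrm{OPT}$.

Call a step *bad* for an edge $e\in F$ if it is a pass, or a focus that does not double the score of $e$. Condition on all draws at smaller depths. By Markov's inequality, a guided node passes with probability at most $\sigma$. A focus is bad for edges of total cost at most $\sigma D$. Hence, if $\mathrm{bad}(e)$ counts the bad steps for $e$ in phase $j$,
$$\mathbb E\Big[\sum_e c(e)\,\mathrm{bad}(e)\Big]\le 20L\cdot2\sigma\,\mathbb E[D_j].\tag{5}$$

Now consider an edge $e$ counted in $D_{j+1}$. Its *share* at a node is its score divided by the total score there. The share is at least $n^{-2}\ge2^{-2L}$ when phase $j$ begins, and it never exceeds $1$.

The edges inside either side have at most $2/3$ of the total score, so a focus multiplies the total by at most $5/3$. It follows that:

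- a focus that doubles the score of $e$ multiplies its share by at least $6/5>2^{1/4}$;
- a bad step multiplies the share by at least $1/2$;
- a split does not decrease the share, and there are at most $s^2\le L$ splits.

If $\mathrm{bad}(e)\le2L$, at least $17L$ steps double the score of $e$. Its final share is then at least $2^{-2L-2L+17L/4}>1$, which is impossible. So $\mathrm{bad}(e)>2L$.

By (5), $\mathbb E[D_{j+1}]\le20\sigma\,\mathbb E[D_j]$. Therefore
$$\mathbb E[D_{3C}]\le(20\sigma)^{3C}\,\mathrm{OPT}\le\sigma^{2C}\,\mathrm{OPT}=\mathrm{OPT}/L^2.$$
Markov's inequality completes the proof. ∎

## 6 Rounding with exact average weight

Fix a host, with its decomposition. For a real function $f$ on $U\cup\{\bot,\top\}$, define
$$\|f\|=\sum_{uv}c(uv)\,|f(u)-f(v)|,\qquad w(f)=\sum_{v\in U}w(v)f(v).$$
Let $\chi_X$ be the indicator of $X\cup\{\top\}$, so that $\|\chi_X\|=g(X)$. This section proves the following lemma.

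**Lemma 6.1.** *There is an integer $R=L^{O(1)}$, depending only on $L$, with the following property. Let $X_1,\dots,X_m\subseteq U$ each have weight $t$ and cost at most $\Gamma$. Let $x$ be a convex combination of the functions $\chi_{X_i}$. For every integer $q\ge R$ there are sets $Y_1,\dots,Y_q\subseteq U$ such that*
$$\sum_jw(Y_j)=qt,\qquad\sum_jg(Y_j)\le q\|x\|+R\,\Gamma.$$
*For $q=2^{O(L)}$, a fast algorithm finds them.*

The point is that $R$ depends on neither $q$ nor $m$.

### 6.1 Stacks and tame functions

A *stack of height $p$* is an integer function $y$ with $0\le y\le p$, $y(\bot)=0$, and $y(\top)=p$. Its level sets $\{v\in U:y(v)\ge j\}$, for $j=1,\dots,p$, have total cost $\|y\|$ and total weight $w(y)$. Its *excess* is $w(y)-pt$. A sum of stacks is a stack, and heights and excesses add. We seek a cheap stack of height $q$ and excess zero.

An integer function $f$ is *$b$-tame* if $\|f\|\le b\Gamma$ and there are $b$ pairs $(i,j)$, not necessarily distinct, such that pointwise
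$$|f|\le\sum_{(i,j)}\mathbf 1_{X_i\triangle X_j}.$$
Negation preserves tameness. The sum of a $b$-tame function and a $b'$-tame function is $(b+b')$-tame.

The *buffer* of $f$ is $\sum_{(i,j)}(\chi_{X_i}+\chi_{X_j})$. It is a stack of height $2b$, excess zero, and norm at most $2b\Gamma$. At every vertex $v$, its value lies between $|f(v)|$ and $2b-|f(v)|$. Hence **the buffer remains a stack when we add any integer function bounded pointwise in absolute value by $|f|$.**

### 6.2 Localizing a function

Let $\|f\|_\nu$ be the part of $\|f\|$ contributed by edges with an end in $V_\nu$. Since no edge joins siblings, $\|f\|_{\nu'}+\|f\|_{\nu''}\le\|f\|_\nu$. Also,
$$\|f\,\mathbf 1_{V_\nu}\|=\|f\|_\nu\quad\text{whenever $f$ vanishes on }B_\nu\cup\{\bot,\top\}.\tag{6}$$

Put two vertices in the same *class* if no $\chi_{X_i}$ distinguishes them. Call a class *free* if it contains no terminal. Let $\mathcal M$ be the space of functions that are constant on classes and zero outside the free classes. A function in $\mathcal M$ is *ternary* if its values lie in $\{-1,0,1\}$.

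For each node $\nu$ and each free class $K$ meeting $B_\nu$, we construct a set $N_{\nu,K}$. For every other class meeting $B_\nu\cup\{\bot,\top\}$, choose a set $X_i\cup\{\top\}$, or the complement of one, that contains $K$ and misses that class. Let $N_{\nu,K}$ be the intersection of these sets. There are at most $k+1$ of them. Make the same choices for siblings.

The edges leaving $N_{\nu,K}$ cost at most $(k+1)\Gamma$. The choices for the two terminal classes show that $N_{\nu,K}\subseteq X_i\setminus X_j$ for some $i$ and $j$. So the indicator of $N_{\nu,K}$ is $(k+1)$-tame.

For $f\in\mathcal M$ define
$$\Pi_\nu f=\sum_K f(K)\,\mathbf 1_{N_{\nu,K}},\qquad f_\nu=(f-\Pi_\nu f)\,\mathbf 1_{V_\nu},$$
where the sum is over the free classes meeting $B_\nu$. Both expressions are linear in $f$. The function $\Pi_\nu f$ agrees with $f$ on $B_\nu$ and on the terminals. At the root $f_\nu=f$, and at a leaf $f_\nu=0$.

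Put $b_0=k(k+1)$. If $f$ is ternary, then $\Pi_\nu f$ is $b_0$-tame, and (6) gives
$$\|f_\nu\|\le\|f\|_\nu+b_0\Gamma.\tag{7}$$

At an internal node, $\Pi_{\nu'}=\Pi_{\nu''}$, and $f-\Pi_{\nu'}f$ vanishes on $Z_\nu$. Therefore
$$\Delta_\nu f:=f_\nu-f_{\nu'}-f_{\nu''}=(\Pi_{\nu'}f-\Pi_\nu f)\,\mathbf 1_{V_\nu}.\tag{8}$$
For ternary $f$, this function is $2b_0$-tame by (6). Moreover, $\Delta_\nu\mathbf 1_K=0$ unless $K$ is one of the at most $k$ free classes meeting $B_{\nu'}$.

### 6.3 Coordinates for weights

For a set $Y$, write $f^Y=\chi_Y-\chi_{X_1}$. Consider all the functions $\Delta_\nu\mathbf 1_K$ and $(f^{X_i})_\nu$. Each is $2b_0$-tame. For the second kind, this follows from (7) and the fact that $f^{X_i}$ is 2-tame. Their weights therefore have absolute value at most $2b_0W$.

Scan these functions. Select one whenever its weight is not a $\{-1,0,1\}$-combination of the weights already selected. Let $\varphi_1,\dots,\varphi_d$ be the selected functions, and put $\omega=(w(\varphi_1),\dots,w(\varphi_d))$.

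The subset sums of the entries of $\omega$ are distinct. Hence $2^d\le4db_0W+1$, and so $d=O(L)$.

For each scanned function $\varphi$, fix $a(\varphi)\in\{-1,0,1\}^d$ with $\omega\cdot a(\varphi)=w(\varphi)$. Take $a(\varphi)=0$ when $w(\varphi)=0$. Define linear maps from $\mathcal M$ to $\mathbb R^d$ by setting $\Phi_\nu=0$ at leaves and, at internal nodes,
$$\Psi_\nu(f)=\sum_{K\text{ free}}f(K)\,a(\Delta_\nu\mathbf 1_K),\qquad \Phi_\nu=\Psi_\nu+\Phi_{\nu'}+\Phi_{\nu''}.$$
Write $\Phi$ for the map at the root. By linearity and (8),
$$\omega\cdot\Psi_\nu(f)=w(\Delta_\nu f),\qquad\omega\cdot\Phi_\nu(f)=w(f_\nu).\tag{9}$$
For ternary $f$, these vectors are integral and $\|\Psi_\nu(f)\|_\infty\le k$.

A *short relation* is a vector $u\in\mathbb Z^d$ with $\omega\cdot u=0$ and $\|u\|_\infty\le k+3$.

**Lemma 6.2.** *The vector $\Phi(x-\chi_{X_1})$ is a real linear combination of at most $d$ short relations.*

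*Proof.* Let $f=f^{X_i}$. By (8) and (9), for each internal node $\nu$ the vector
$$\Psi_\nu(f)+a(f_{\nu'})+a(f_{\nu''})-a(f_\nu)$$
is a short relation. These vectors sum to $\Phi(f)-a(f)$. Since $X_i$ and $X_1$ have equal weight, $a(f)=0$.

Thus each $\Phi(f^{X_i})$ lies in the span of the listed relations. So does their convex combination $\Phi(x-\chi_{X_1})$. Choose a basis of the span from the list. ∎

### 6.4 Realizing a fraction of a set

The next lemma replaces a fractional copy of a set by a stack of small height.

**Lemma 6.3.** *Let $Y\subseteq U$ satisfy $f^Y\in\mathcal M$, and let $0\le\theta\le1$. There is a stack $y$ of height $L^{O(1)}$ and a vector $v\in\mathbb Z^d$ such that $y$ has excess $\omega\cdot v$ and*
$$\|y\|\le\theta\,g(Y)+L^{O(1)}\Gamma,\qquad\|v-\theta\,\Phi(f^Y)\|_\infty\le L^{O(1)}.$$

*Proof.* Write $f=f^Y$. Maintain coefficients $\theta_\nu\in[0,1]$ on an antichain of nodes, beginning with $\theta$ at the root.

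In each round, replace every node that has a fractional coefficient by its two children, giving both that coefficient. Such a node is simply dropped if it is a leaf. Then replace the coefficients of the new nodes by a basic optimal solution of the following linear program, whose sums range over the new nodes:
$$\text{minimize }\sum_\nu\theta_\nu\|f\|_\nu\quad\text{subject to}\quad\sum_\nu\theta_\nu\Phi_\nu(f)\text{ being unchanged},\quad 0\le\theta_\nu\le1.$$
There are $d$ equations, so at most $d$ coefficients remain fractional.

After at most $3L+1$ rounds, no fractional coefficient is left. In total, $O(L^2)$ nodes have been replaced. Each replacement changes $\sum\theta_\nu\Phi_\nu(f)$ by $\theta_\nu\Psi_\nu(f)$, whose coordinates are at most $k$ in absolute value. No operation increases $\sum\theta_\nu\|f\|_\nu$.

Let $\mathcal A$ be the set of nodes with final coefficient $1$, and put $v=\sum_{\nu\in\mathcal A}\Phi_\nu(f)$. Then
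$$|\mathcal A|=O(L^2),\qquad\|v-\theta\Phi(f)\|_\infty=O(kL^2),\qquad\sum_{\nu\in\mathcal A}\|f\|_\nu\le\theta\|f\|\le\theta g(Y)+\Gamma.$$

Let $\beta_\nu$ be the buffer of $\Pi_\nu f$, and define
$$y=\chi_{X_1}+\sum_{\nu\in\mathcal A}(f_\nu+\beta_\nu).$$
To see that $y$ is a stack, rewrite it as
$$y=\Big(\chi_{X_1}+\sum_{\nu\in\mathcal A}f\,\mathbf 1_{V_\nu}\Big)+\sum_{\nu\in\mathcal A}\big(\beta_\nu-(\Pi_\nu f)\,\mathbf 1_{V_\nu}\big).$$
The sets $V_\nu$ for $\nu\in\mathcal A$ are disjoint. The first term equals $\chi_Y$ on them and $\chi_{X_1}$ elsewhere, so it is a stack of height $1$. Each remaining term is a stack of height $2b_0$, by the buffer property.

By (9), the excess of $y$ is $\omega\cdot v$. By (7),
$$\|y\|\le\Gamma+\sum_{\nu\in\mathcal A}\big(\|f\|_\nu+3b_0\Gamma\big)\le\theta g(Y)+L^{O(1)}\Gamma.\qquad∎$$

*Proof of Lemma 6.1.* Threshold $x$ at a uniformly random level in $(0,1]$. This expresses $x$ as a convex combination $\sum_Y\lambda_Y\chi_Y$ of at most $n+1$ level sets, with $\sum_Y\lambda_Yg(Y)=\|x\|$. Each $f^Y$ lies in $\mathcal M$, because $x$ is constant on classes. Put
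$$z=\Phi(x-\chi_{X_1})=\sum_Y\lambda_Y\Phi(f^Y).$$

Replace $\lambda$ by a basic solution that minimizes $\sum_Y\lambda_Yg(Y)$ subject to $\lambda\ge0$, $\sum_Y\lambda_Y=1$, and $\sum_Y\lambda_Y\Phi(f^Y)=z$. At most $d+1$ sets now have nonzero coefficients.

Let $p\ge0$ be an integer. For each of these sets $Y$, take $\lfloor p\lambda_Y\rfloor$ copies of $\chi_Y$. Also take the stack of Lemma 6.3, with $\theta$ equal to the fractional part of $p\lambda_Y$. Add all these stacks. Since $\chi_Y$ has excess $\omega\cdot\Phi(f^Y)$, the sum has:

- height within $L^{O(1)}$ of $p$;
- norm at most $p\|x\|+L^{O(1)}\Gamma$;
- excess $\omega\cdot v$, for an integer vector $v$ with $\|v-pz\|_\infty\le L^{O(1)}$.

By Lemma 6.2, $pz=\sum_j\tau_ju_j$ for real numbers $\tau_j$ and at most $d$ short relations $u_j$. Put $v'=v-\sum_j\lfloor\tau_j\rfloor u_j$. Then $v'$ is integral, $\omega\cdot v'=\omega\cdot v$, and $\|v'\|_\infty\le L^{O(1)}$.

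The function $-\sum_i v'_i\varphi_i$ is therefore $L^{O(1)}$-tame, and its weight is $-\omega\cdot v$. Add this function and its buffer to the stack. The excess becomes zero.

The resulting stack has height within $R_1$ of $p$ and norm at most $p\|x\|+R_1\Gamma$, for an integer $R_1=L^{O(1)}$ that depends only on $L$. Choose $p=q-R_1$, and raise the height to $q$ by adding at most $2R_1$ copies of $\chi_{X_1}$. The level sets satisfy the lemma with $R=3R_1$.

The construction uses only linear programming, linear algebra, and searches over $\{-1,0,1\}^d$, so it is fast. ∎

## 7 Candidate lists

The crude solutions come from Räcke's theorem.

**Lemma 7.1 (Räcke [Räc08]).** *Given a graph with integer edge costs and at most $n$ vertices, one can compute in polynomial time a family of trees with nonnegative integer edge costs, each containing the graph's vertices. Let $T(X)$ be the least cost of separating $X$ from the other graph vertices in the tree $T$. For every $X$,*
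$$\mathrm{cut}(X)\le\min_TT(X)\le\alpha\,\mathrm{cut}(X),$$
*where $\alpha=O(\log n)$.*

We take $\alpha$ to be a positive integer, so $\alpha=O(L)$. Apply the lemma to the inner graph of a network, and define
$$\tilde g(X)=g(X)-\mathrm{in}(X)+\min_TT(X),\qquad \mathcal F_{t,\Gamma}=\{X:w(X)=t,\ \tilde g(X)\le\Gamma\}.$$
Then
$$g(X)\le\tilde g(X)\le g(X)+\alpha\,\mathrm{in}(X).\tag{10}$$
Only $2^{O(L)}$ pairs of integers $(t,\Gamma)$ are relevant.

Any linear function can be minimized over $\mathcal F_{t,\Gamma}$ by a fast algorithm. Run a dynamic program on each tree, recording the side of the current node, the accumulated weight, and the accumulated cost. An edge to a terminal contributes a cost that depends on the side of at most one vertex, so these edges are easily included.

By the equivalence of optimization and separation [GLS88, Chapter 6], a fast algorithm can therefore minimize $\|x\|$ over
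$$\mathrm{conv}\{\chi_X:X\in\mathcal F_{t,\Gamma}\}.\tag{11}$$
It can also express the minimizer as a convex combination of at most $n+1$ vertices of this polytope. The objective becomes linear after one variable is introduced for each edge.

**Lemma 7.2.** *There is an integer $q=L^{O(1)}$ and a fast algorithm that, given a piece $P$, returns a list $\mathcal L(P)$ of subsets of $U$. For every $X\subseteq U$:*

*(a) some $X'\in\mathcal L(P)$ satisfies $w(X')=w(X)$ and $g_P(X')\le g_P(X)+\alpha\,\mathrm{in}_P(X)$;*

*(b) some $Y_1,\dots,Y_q\in\mathcal L(P)$, not necessarily distinct, satisfy*
$$\frac1q\sum_jw(Y_j)=w(X),\qquad\frac1q\sum_jg_P(Y_j)\le(1+3\sigma)g_P(X).$$

*Proof.* For each attainable weight, list a set of that weight that minimizes $\tilde g_P$. By (10), this gives (a).

Put $q=R(1+\alpha)s$. For every host $H$ from Lemma 4.6 and every nonempty family $\mathcal F_{t,\Gamma}$ of $H$, compute a minimizer $x$ over (11). Apply Lemma 6.1, and list the $q$ sets it returns.

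Now fix $X$. Some host has $g_H(X)\le(1+\sigma)g_P(X)$. For that host take $t=w(X)$ and $\Gamma=\tilde g_H(X)\le(1+\alpha)g_H(X)$. Since $\chi_X$ lies in (11), we have $\|x\|\le g_H(X)$. The listed sets have average weight $t$, and
$$\frac1q\sum_jg_P(Y_j)\le\frac1q\sum_jg_H(Y_j)\le\|x\|+\frac{R\,\Gamma}{q}\le(1+\sigma)g_H(X)\le(1+3\sigma)g_P(X).\qquad∎$$

## 8 The approximation scheme

It remains to choose one candidate in each piece. A *sunflower with $q$ petals* is a family of $q$ distinct sets whose pairwise intersections are all equal. The *petals* are what remains of the sets when the common intersection is removed.

**Lemma 8.1 (Erdős and Rado [ER60]).** *Every family of more than $r!\,(q-1)^r$ distinct sets of size $r$ contains a sunflower with $q$ petals.*

**Lemma 8.2.** *There is an integer $M=L^{O(1)}$ with the following property. Let pieces $P_i$ have disjoint nonterminal vertex sets $U_i$ and cost functions $g_i$, and let $S_i\subseteq U_i$. After setting aside fewer than $M$ pieces, one can choose $X_i\in\mathcal L(P_i)$ in each remaining piece so that, summing over the remaining pieces,*
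$$\sum_iw(X_i)=\sum_iw(S_i),\qquad\sum_ig_i(X_i)\le(1+3\sigma)\sum_ig_i(S_i).$$

*Proof.* Let $Y_{i,1},\dots,Y_{i,q}$ be the sets that Lemma 7.2(b) provides for $S_i$. Give piece $i$ the *error vector*
$$\big(w(Y_{i,j})-w(S_i)\big)_{j=1}^q.$$
Its coordinates sum to zero. Put $r=q(L+2)$ and $M=2qr^2$.

Consider any $M$ pieces. Since they are disjoint, the sum of the error vectors of any subfamily lies in $\{-W,\dots,W\}^q$. This set has at most $2^r$ elements. There are $\binom Mr\ge(2qr)^r$ subfamilies of size $r$. So at least $(qr)^r>r!\,(q-1)^r$ of them have the same sum.

By Lemma 8.1, these subfamilies contain a sunflower with $q$ petals. The petals $I_1,\dots,I_q$ are disjoint and nonempty, and they all have the same error sum $u\in\mathbb Z^q$.

Choose a cyclic shift $a$ modulo $q$, and put $X_i=Y_{i,j+a}$ for every $i\in I_j$. For every shift, the total error in weight is $\sum_ju_{j+a}=0$. Over the $q$ shifts, each piece uses each of its $q$ sets once. Hence some shift costs at most $1+3\sigma$ times the cost of the sets $S_i$ in these pieces.

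Fix that shift and remove the pieces in the petals. Repeat until fewer than $M$ pieces remain. ∎

> **Algorithm 2.** The approximation scheme.
>
> 1. Build the search tree, and compute $\mathcal L(P)$ at every node.
> 2. Process the nodes bottom-up. At a node with piece $P$, store for each weight the cheapest set, under $g_P$, among:
>    - the members of $\mathcal L(P)$;
>    - the sets stored at its pass and focus children;
>    - the sets $Z_1\cup X'\cup X''$, where $X'$ and $X''$ are stored at the two children of the split for $Z_1$.
> 3. Return the set of weight $t$ stored at the root.

*Proof of Theorem 1.2.* Algorithm 2 is fast by Lemmas 5.1 and 7.2. It always returns a set of weight $t$, by Lemma 7.2(a) at the root.

Put $\eta=\sigma/(\alpha M)$. Then $\ln(1/\eta)=O(\log L)=O(C\log s)$. This is at most $s$, because $s\ge C^2$ and $C$ is large. We may therefore use $\eta$ to define the guided subtree. Suppose that the event of Lemma 5.3 occurs.

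Apply Lemma 8.2 to the pieces at the small nodes. For the pieces it sets aside, and for the unfinished pieces, let $X_i$ be the substitute for $S_i$ given by Lemma 7.2(a). Summing over all stopping nodes, we have $\sum_iw(X_i)=\sum_iw(S_i)$. By Lemmas 5.2 and 5.3,
$$\begin{aligned}
\sum_ig_i(X_i)&\le(1+3\sigma)\sum_ig_i(S_i)+\alpha\Big(M\eta+\frac{2}{L^2}\Big)\mathrm{OPT}\\
&\le\Big((1+3\sigma)(1+\sigma)+\sigma+\frac{2\alpha}{L^2}\Big)\mathrm{OPT}\\
&=(1+O(\sigma))\,\mathrm{OPT}.
\end{aligned}$$

Every vertex outside the stopping pieces is a portal of a guided split, where it was placed on the same side as in $S$. So the sets $X_i$, together with the sets $Z_1$ of the guided splits, have total weight exactly $t$.

By (1) and (4), a set combined at a split costs no more than the sum of the costs of its two parts. Induction up the guided subtree shows that the root stores a set of weight $t$ and cost at most $\sum_ig_i(X_i)$. ∎

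Theorem 1.1 is the case $h=5$, with unit weights and $t=\lfloor n/2\rfloor$.

*Proof of Corollary 1.3.* Following [GSV99, FKM15], replace $w(v)$ by $\lfloor w(v)\,n/(\xi W)\rfloor$. The new weights sum to at most $n/\xi$. A set of original weight $bW$ has new weight in $[bn/\xi-n,\ bn/\xi]$. Conversely, every set with new weight in that interval has original weight in $[(b-\xi)W,(b+\xi)W]$. Apply Theorem 1.2 to each attainable target in the interval, and return the cheapest result. ∎

## 9 Linear arrangement

*Proof of Theorem 1.4.* Use the parameters of Section 3 with unit weights. The optimum is at least the largest edge cost $c^*$, so we may round costs up to multiples of $\sigma c^*/n^3$ and then scale them to integers.

The cost of an arrangement is the sum of its prefix cuts. By Lemma 4.6, it therefore suffices to find a $(1+O(\sigma))$-approximate arrangement of each host of $G$.

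A *layout* at a decomposition node $\nu$ is an ordering of $B_\nu\cup V_\nu$. Its cost counts only the edges with an end in $V_\nu$. The vertices of $B_\nu$ divide the layout into *gaps*.

A gap holding $p$ vertices has $p+1$ slots, lying before, between, and after them. Its *profile* $a(0),\dots,a(p)$ records the cost of the counted edges passing over each slot. The cost of the layout is the sum of all profile entries. The *envelope* $\check a$ is the largest convex function below $a$.

A layout at $\nu$ arises from two child layouts that order $B_\nu\cup Z_\nu$ alike, in three steps:

1. Interleave each pair of corresponding gaps.
2. Add the edges within $B_\nu\cup Z_\nu$ that have an end in $Z_\nu$. This adds to each profile a constant determined by the order of $B_\nu\cup Z_\nu$.
3. Concatenate the gaps separated by vertices of $Z_\nu$.

An interleaving of gaps with profiles $a$ and $a'$ is a monotone lattice path, along which the new profile is $a(i)+a'(j)$. Its *extra cost*, beyond the two old costs, is $a(i)$ for each step that advances $j$, plus $a'(j)$ for each step that advances $i$.

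Let $\kappa(\check a,\check a')$ be the minimum extra cost when both profiles are replaced by their envelopes. Every interleaving has extra cost at least $\kappa(\check a,\check a')$. Its envelope is at least the convex function
$$p\mapsto\min_{i+j=p}\big(\check a(i)+\check a'(j)\big).$$

The *canonical* interleaving traverses the maximal linear segments of the two envelopes in increasing order of slope. It attains both bounds. Indeed, exchanging adjacent steps shows that slope order is optimal for the envelopes. Moreover, one index advances only while the other rests at the end of a segment, where profile and envelope agree. Both bounds are monotone and positively homogeneous in the envelopes, and so is the envelope of a concatenation.

The *signature* of a layout consists of the order of $B_\nu$, the gap sizes, and the envelope values at integer points, with positive values rounded up to powers of $1+\sigma/L$. A positive envelope value lies between $1/n$ and $2^{O(L)}$. Each rounded envelope is first nonincreasing and then nondecreasing, so it changes value only $L^{O(1)}$ times. There are therefore $2^{L^{O(1)}}$ signatures.

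At a leaf, store all orders of the boundary. At an internal node, combine all compatible pairs of stored child layouts canonically, and keep the cheapest layout for each signature.

Fix an optimal arrangement of the host. By induction, a node of height $j$ stores a layout with the same boundary order and gap sizes as the restriction of that arrangement, and with cost and envelopes at most $(1+\sigma/L)^j$ times as large. Canonical combination preserves such a bound, and passing to the stored layout of the same signature loses one more factor $1+\sigma/L$. At the root, the ratio is $(1+\sigma/L)^{3L}=1+O(\sigma)$. ∎

**Final remarks.** The exponents in Theorem 1.2 are absolute but large, and we have not tried to reduce them. Randomness enters only when Algorithm 1 draws a separator. Can that step be made deterministic? Can the dependence on $1/\varepsilon$ be made quasi-polynomial? The rounding in Section 6 relies on level sets, and hence on there being two sides. It would be interesting to find an efficient scheme for partitions into three or more equal parts.
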